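\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ov}{\mathrm{ov}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\tP}{\widetilde{P}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}[section]
\numberwithin{equation}{section}

\title{A Law of the Iterated Logarithm for Stable Matchings: With an Application to Inference under Unknown Selection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how much the choice among stable matchings can change what a researcher observes in a large marriage market.
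There are $n$ men and $n$ women, with logit preferences at or near the uniformly random benchmark, and any stable matching may be realized.
First, we show that the stable matchings lie asymptotically on a curve of length $\ln n$, along which the share of common couples decays exponentially.
Second, we show that sample moments of the couples' characteristics follow an Ornstein--Uhlenbeck process along this curve, and hence obey a law of the iterated logarithm and a Gumbel limit.
Finally, we construct selection rules that make markets with different preferences indistinguishable.
Consequently, no estimator of the match surplus is root-$n$ consistent under unrestricted selection.
The local minimax error is $\sqrt{2\ln\ln n/n}$, with the exact constant, and the detection boundary for sorting preferences is twice this quantity.
\end{abstract}

\section{Introduction}

Stability (Gale and Shapley, 1962) is the standard solution concept for two-sided markets without transfers, and data on who matches with whom are widely used to learn about preferences.\footnote{Chiappori and Salani\'e (2016) survey the econometrics of matching.}
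A market can have many stable matchings, and the theory does not say which one is realized.
The model is therefore incomplete in the sense of Tamer (2003).

Studies of large markets have treated this multiplicity in two ways.
One group works in settings where it is absent or asymptotically small.
This is achieved by outside options in Menzel (2015), by vertical preferences in Diamond and Agarwal (2017), by strongly correlated college preferences in Schwartz and Song (2021), and by unequal numbers of men and women in Ashlagi, Kanoria and Leshno (2017).
The other group keeps the balanced market of Knuth (1976), where the multiplicity is severe, and looks for properties shared by all stable matchings.
Under uniformly random preferences, the expected number of stable matchings is about $n\ln n/e$ (Pittel, 1989), and the welfare levels of the two sides lie on a hyperbola (Pittel, 1992; see also Dzierzawa and Om\'ero, 2000).
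Ashlagi, Braverman and Zhao (2023) study logit preferences and find the limiting distribution of welfare in every stable matching.

The results for balanced markets are laws of large numbers.
They leave open the question that matters for inference: is the choice of stable matching also harmless at the scale of sampling error?
To our knowledge, this has not been answered even for uniformly random preferences.
In that case, Pittel's count and a union bound show that a sample moment can be moved by at most $O_P(\sqrt{\ln n/n})$, while nothing known excludes the parametric rate $n^{-1/2}$.

In this paper, we show that the answer is negative and that the correct order is neither of these.
The largest displacement of a standardized moment is $(1+o_P(1))\sqrt{2\ln\ln n/n}$.
Moreover, this loss cannot be avoided by using the data differently.
We obtain the exact minimax constants for estimation and testing, uniformly over a shrinking neighborhood of the benchmark, together with a confidence set whose worst-case coverage is asymptotically exact.

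The argument has three steps.
The first describes the set of stable matchings.
We position each one by the logarithm of the men's total cost and prove that two matchings at distance $\sigma$ share a fraction $e^{-\sigma}$ of their couples.
This step uses Knuth's integral method, which Pittel (1992) and Lennon and Pittel (2009) developed for rotations and for pairs of matchings.
The hyperbola and the smallness of rotations go back to Pittel (1992), and we rederive them in the form we need.
The second step turns the overlap formula into a Gaussian approximation, to which the limit theory of Darling and Erd\H{o}s (1956) and Horv\'ath (1993) applies.
It shows that a free choice among all stable matchings is worth only about $\ln n$ independent draws.
The third step resamples among these draws to imitate another market.
Resampling of this kind is familiar from channel resolvability (Han and Verd\'u, 1993) and importance sampling (Chatterjee and Diaconis, 2018).

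\paragraph{Organization of the paper:}
Section 2 sets up the model.
Section 3 describes the set of stable matchings and the behavior of moments over it.
Section 4 derives the consequences for inference, and Section 5 concludes.
The proofs are collected in the Appendix.

\paragraph{Notation:}
We write $\|\cdot\|$ for the Euclidean or operator norm, $d_{\mathrm{TV}}$ for total variation distance, and w.p.a.1 for ``with probability approaching one''.
The letter $c$ is a positive constant that may change between appearances, and $\tO(a_n)$ means $O(a_n(\ln n)^c)$.
We set $r_n\equiv\sqrt{2\ln\ln n}$.

\section{Model Setup}

\subsection{A random marriage market}

There are $n$ men, indexed by $i$, and $n$ women, indexed by $j$, with observed characteristics $x_i$ and $z_j$ in standard Borel spaces.
If $i$ and $j$ marry, their respective utilities are
\[
w(x_i,z_j)^\top\alpha+\epsilon_{i,j}\qquad\text{and}\qquad w(x_i,z_j)^\top\beta+\epsilon'_{i,j},
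\]
where $w$ is a known function with values in $\mathbb R^d$ and $d$ is fixed.
Everyone prefers any partner to remaining single.
The parameter of interest is the surplus coefficient $\theta\equiv\alpha+\beta$, and we write $h\equiv\sqrt n\,\theta$.

\begin{assumption}\label{as:1}
(i) The $x_i$ have law $F$, the $z_j$ have law $G$, the shocks are standard Gumbel, and all these variables are independent.
(ii) The function $w$ is bounded and measurable, $\int w(x,z)\,dG(z)=0$ for all $x$, $\int w(x,z)\,dF(x)=0$ for all $z$, and $\iint ww^\top dF\,dG=I_d$.
\end{assumption}

\begin{assumption}\label{as:2}
$(\alpha,\beta)\in\Theta_n\equiv\{(\alpha,\beta):\|\alpha\|,\|\beta\|\le\sqrt{\ln n/n}\}$.
\end{assumption}

Assumption \ref{as:1}(i) is the logit specification.
Part (ii) says that $w$ consists of standardized interaction terms.
At $\alpha=\beta=0$, the preference lists are independent and uniformly random.
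Assumption \ref{as:2} places the parameters in a neighborhood of this point that is wide compared with $r_n/\sqrt n$.
All limits and all order symbols below are uniform over $\Theta_n$.

\begin{example}[Two groups]\label{ex}
Let $x_i$ and $z_j$ be uniform on $\{-1,1\}$, and let $w(x,z)=xz$.
Then $\theta$ measures the joint preference for marrying within one's group.
\end{example}

It is convenient to replace utilities by costs.
Let $e^{-\text{utility}}$ be denoted by $\xi_{i,j}$ for the man and by $\zeta_{i,j}$ for the woman, and put
\[
U_{i,j}\equiv1-e^{-\xi_{i,j}},\qquad V_{i,j}\equiv1-e^{-\zeta_{i,j}}.
\]
Smaller costs are better, and at $\alpha=\beta=0$ the costs are independent and uniform on $(0,1)$.
A matching is a bijection $\mu$ from men to women.
It gives costs $u_i(\mu)\equiv U_{i,\mu(i)}$ and $v_j(\mu)\equiv V_{\mu^{-1}(j),j}$, with totals $s(\mu)\equiv\sum_iu_i(\mu)$ and $t(\mu)\equiv\sum_jv_j(\mu)$.
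A pair $(i,j)$ blocks $\mu$ if $U_{i,j}<u_i(\mu)$ and $V_{i,j}<v_j(\mu)$, and $\mu$ is stable if no pair blocks it.
We write $\cS$ for the set of stable matchings, and $\mu^M$ and $\mu^W$ for the man-optimal and woman-optimal ones.

\subsection{Selection and data}

A \textit{selection rule} picks an element of $\cS$.
It may be randomized, and it may depend on the parameters, the characteristics and the shocks.
This is the unrestricted view of selection taken, for example, by Epstein, Kaido and Seo (2016).
If $\mu$ is selected, the researcher observes the couples
\[
D_n(\mu)\equiv\big((x_i,z_{\mu(i)})\big)_{1\le i\le n}.
\]
The natural statistic and the corresponding estimator are
\[
Z_n(\mu)\equiv\frac1{\sqrt n}\sum_{i=1}^nw(x_i,z_{\mu(i)}),\qquad \widehat\theta_n\equiv\frac{Z_n(\mu)}{\sqrt n}.
\]

\section{The Set of Stable Matchings}

\subsection{Overlap between stable matchings}

Define the \textit{position} of a matching and the \textit{overlap} of two matchings by
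\[
\tau(\mu)\equiv\ln s(\mu),\qquad \ov(\mu,\nu)\equiv\frac1n\big|\{i:\mu(i)=\nu(i)\}\big|.
\]
Our first result says that the positions determine all overlaps simultaneously.

\begin{theorem}[Overlap]\label{th:overlap}
Under Assumptions \ref{as:1} and \ref{as:2}, there is a constant $c$ such that the following hold w.p.a.1.
\begin{enumerate}
\item[(i)] For all $\mu,\nu\in\cS$, $\big|\ov(\mu,\nu)-e^{-|\tau(\mu)-\tau(\nu)|}\big|\le cn^{-1/10}$.
\item[(ii)] For all $\mu,\nu\in\cS$, one of the two is weakly preferred by all but $cn^{9/10}$ men.
\item[(iii)] The positions $\tau(\mu^M)$ and $\tau(\mu^W)$ are within one of $\ln\ln n$ and $\ln n-\ln\ln n$, respectively. Every point between them is within $cn^{-1/10}$ of the position of a stable matching.
\end{enumerate}
\end{theorem}

Thus, the lattice of stable matchings is asymptotically a chain without gaps.
Doubling the men's total cost dissolves half of the couples, wherever one starts.
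We have not tried to optimize the exponent $1/10$.

\subsection{Gaussian approximation and the iterated logarithm}

Let $Y$ denote the stationary Ornstein--Uhlenbeck process in $\mathbb R^d$, that is, the continuous centered Gaussian process with $\E[Y(\sigma)Y(\sigma')^\top]=e^{-|\sigma-\sigma'|}I_d$.

\begin{theorem}[Gaussian approximation]\label{th:ou}
Under Assumptions \ref{as:1} and \ref{as:2}, the market and $Y$ can be constructed, for each $n$, on one probability space so that
\[
\max_{\mu\in\cS}\big\|Z_n(\mu)-h-Y(\tau(\mu))\big\|=o_P\big((\ln n)^{-1/3}\big).
\]
\end{theorem}

To state the consequences, let $b_n\equiv2\ln\ln n+\frac d2\ln\ln\ln n-\ln\Gamma(d/2)$.

\begin{theorem}[Iterated logarithm]\label{th:lil}
Under Assumptions \ref{as:1} and \ref{as:2}, the following hold.
\begin{enumerate}
\item[(i)] The set $\{(Z_n(\mu)-h)/r_n:\mu\in\cS\}$ converges in probability, in Hausdorff distance, to the closed unit ball of $\mathbb R^d$.
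\item[(ii)] For every $y\in\mathbb R$, $\Pr\big(r_n\max_{\mu\in\cS}\|Z_n(\mu)-h\|\le b_n+y\big)\to\exp(-2e^{-y})$.
\item[(iii)] If $\mu$ is $\mu^M$, $\mu^W$, or a uniform draw from $\cS$, then $Z_n(\mu)-h\overset{d}{\to}N(0,I_d)$.
\end{enumerate}
\end{theorem}

Part (iii) shows that conventional inference is valid under these familiar selection rules.
By part (i), a chi-square test based on $Z_n$ nevertheless has worst-case size tending to one.
In Example \ref{ex} with $\alpha=\beta=0$, the largest and smallest numbers of within-group couples in a stable matching are
\[
\frac n2\pm(1+o_P(1))\sqrt{\frac{n\ln\ln n}{2}}.
\]

\section{Inference under Unknown Selection}

\subsection{What a selection rule can imitate}

Theorem \ref{th:lil} concerns one statistic.
One might hope that a selection rule which shifts this statistic leaves some other trace in the data.
The next theorem shows that it need not.
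For $g\in\mathbb R^d$ with $\|g\|=o(\sqrt n)$, let $Q_g$ be the law of $n$ independent couples, each having density $1+n^{-1/2}g^\top w(x,z)$ with respect to $F\times G$.

\begin{theorem}[Imitation]\label{th:mimic}
Under Assumptions \ref{as:1} and \ref{as:2}, fix $\eta\in(0,1)$.
For every $g$ with $\|g-h\|\le(1-\eta)r_n$, there is a selection rule under which the total variation distance between the law of $D_n(\mu)$ and $Q_g$ tends to zero, uniformly in $g$.
\end{theorem}

The rule is explicit.
Let
\begin{equation}\label{eq:bulk}
K\equiv\Big\lfloor\frac{\ln n}{3\ln\ln n}\Big\rfloor,\qquad \sigma_l\equiv\frac{\ln n}{3}+l\ln\ln n\quad(l=0,\dots,K),
\end{equation}
and let $\mu_l$ be the stable matching whose position is closest to $\sigma_l$.
The rule selects $\mu_l$, for $1\le l\le K$, with probability proportional to
\begin{equation}\label{eq:weights}
\pi_l\equiv\min\Big\{\frac{dQ_g}{dQ_h}\big(D_n(\mu_l)\big),\ (\ln n)^{1-\eta}\Big\}.
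\end{equation}

\begin{remark}[Observed identities]
This rule commutes with relabeling the women, so the selected bijection $\mu$ is uniform and independent of $D_n(\mu)$.
Hence the lower bounds below also hold if the researcher observes the bijection itself.
\end{remark}

\subsection{Minimax estimation and testing}

In the next theorem, ``worst case'' refers to all $(\alpha,\beta)\in\Theta_n$ and all selection rules.

\begin{theorem}[Minimax inference]\label{th:minimax}
Under Assumptions \ref{as:1} and \ref{as:2}, the following hold.
\begin{enumerate}
\item[(i)] Fix $\eta\in(0,1)$. The worst-case probability that $\sqrt n\|\widehat\theta_n-\theta\|>(1+\eta)r_n$ tends to zero. For any estimator $\widetilde\theta_n$, the worst-case probability that $\sqrt n\|\widetilde\theta_n-\theta\|>(1-\eta)r_n$ is at least $1/2-o(1)$.
\item[(ii)] Consider testing $\theta=0$ against $\sqrt n\|\theta\|\ge\kappa r_n$. If $\kappa>2$, both worst-case error probabilities of the test $\mathbf 1\{\|Z_n(\mu)\|>\kappa r_n/2\}$ tend to zero. If $0<\kappa<2$, the sum of the two is at least $1-o(1)$ for every test.
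\item[(iii)] Fix $\gamma\in(0,1)$, and let $y_\gamma$ solve $\exp(-2e^{-y_\gamma})=1-\gamma$. The worst-case coverage of
\[
\big\{\theta:\sqrt n\|\widehat\theta_n-\theta\|\le(b_n+y_\gamma)/r_n\big\}
\]
tends to $1-\gamma$. Conversely, take any confidence set with worst-case coverage at least $1-\gamma-o(1)$. When $\alpha=\beta=0$ and $\mu^M$ is selected, its expected volume is at least $1-\gamma-o(1)$ times that of a ball of radius $r_n/\sqrt n$.
\end{enumerate}
\end{theorem}

The lower bounds remain true when $\beta=0$ is known, so they are caused by selection and not by the unknown division of the surplus.
They also apply to every parameter space that contains a fixed neighborhood of the origin.
In particular, no estimator is uniformly root-$n$ consistent on such a space.
Part (iii) adds that a robust confidence set must pay the factor $r_n$ even when the actual selection is benign.

\section{Conclusion}

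This paper determined the large-scale shape of the set of stable matchings in a balanced random market and the limit law of sample moments over that set.
The choice of stable matching matters beyond the scale of sampling error, by exactly the factor $\sqrt{2\ln\ln n}$.

The results have some limitations.
First, although the impossibility of uniform root-$n$ estimation is global, our upper bounds are proved only on $\Theta_n$, with $F$ and $G$ known.
We do not claim that the same rate is attainable at a fixed nonzero parameter.
Second, the market is exactly balanced.
With unequal sides the core is small (Ashlagi, Kanoria and Leshno, 2017), and we expect the additional factor to disappear.
Finally, the factor grows slowly, with $r_n\approx2.1$ at $n=10^4$, and Gumbel approximations of this type are known to converge slowly.
We have not studied finite-sample critical values.

\appendix
\section{Notations and Standard Results}

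We write $P$ for the law of the market, $P_0$ for its law at $\alpha=\beta=0$, and $\mathbf x\equiv(x_1,\dots,x_n)$.
Throughout, $n$ is sufficiently large.
Put
\[
m\equiv5\ln n,\qquad M\equiv2m^2,\qquad L\equiv(\ln n)^4,\qquad \Phi(x,x')\equiv\int w(x,z)w(x',z)^\top dG(z).
\]
The function $\Phi$ is bounded, and Assumption \ref{as:1} gives
\begin{equation}\label{eq:Phi}
\E\,\Phi(x_i,x_{i'})=\mathbf 1\{i=i'\}I_d.
\end{equation}
For a stable matching $\mu$, define, with $\min\emptyset\equiv1$,
\[
\widehat u_i(\mu)\equiv\min\{U_{i,j}:V_{i,j}<v_j(\mu)\},\qquad \widehat v_j(\mu)\equiv\min\{V_{i,j}:U_{i,j}<u_i(\mu)\}.
\]
Stability implies $\widehat u_i\ge u_i$ and $\widehat v_j\ge v_j$.
We use the following published results.

\paragraph{(F1) Lattice and rotations} (Knuth, 1976; Irving and Leather, 1986; Gusfield and Irving, 1989).
Write $\mu\preceq\nu$ if $u_i(\mu)\le u_i(\nu)$ for all $i$.
On $\cS$, this is equivalent to $v_j(\mu)\ge v_j(\nu)$ for all $j$.
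The set $\cS$ is a lattice with least element $\mu^M$ and greatest element $\mu^W$.
The meet $\mu\wedge\nu$ gives each man the better of his two partners, and the join $\mu\vee\nu$ gives him the worse.
If $\nu$ covers $\mu$, meaning that it is an immediate successor, then $u_i(\nu)=\widehat u_i(\mu)$ for every man whose partner changes.
Symmetrically, $v_j(\mu)=\widehat v_j(\nu)$ for every woman whose partner changes.

\paragraph{(F2) Uniform markets} (Pittel, 1989).
Under $P_0$, $\E|\cS|=(1+o(1))e^{-1}n\ln n$.
The sum of the ranks that the men give to their wives in $\mu^W$ is $(1+o_P(1))n^2/\ln n$.

\paragraph{(F3) Bounded differences} (McDiarmid, 1989).
Let $f$ be a function of $n$ independent variables that changes by at most $a$ when one variable changes.
Alternatively, let $f$ be a function of a uniform permutation of $n$ objects that changes by at most $a$ under a transposition.
Then $\E\exp\{\vartheta(f-\E f)\}\le\exp(n\vartheta^2a^2/2)$ for all $\vartheta\in\mathbb R$.

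\paragraph{(F4) Yurinskii's coupling} (Pollard, 2002, Chapter 10).
Let $S=\sum_jX_j$ be a sum of independent centered vectors in $\mathbb R^k$, let $\delta>0$, and let $B=k\delta^{-3}\sum_j\E\|X_j\|^3$.
Then $S$ can be coupled with $T\sim N(0,\mathrm{Var}\,S)$ so that $\Pr(\|S-T\|>3\delta)\le cB(1+|\ln B|/k)$, with $c$ universal.

\paragraph{(F5) Ornstein--Uhlenbeck maxima} (Horv\'ath, 1993, after rescaling time by two).
As $T\to\infty$,
\[
\Pr\Big(\sqrt{2\ln T}\sup_{0\le\sigma\le T}\|Y(\sigma)\|\le2\ln T+\frac d2\ln\ln T-\ln\Gamma(d/2)+y\Big)\to\exp(-2e^{-y}).
\]

\section{Proofs of Theorems}

\begin{lemma}\label{lem:pairs}
Under $P_0$, the following hold w.p.a.1:
(i) $|s(\mu)t(\mu)-n|\le n^{4/5}$ for all $\mu\in\cS$;
(ii) $|s(\mu)/s(\nu)-\ov(\mu,\nu)|\le cn^{-1/5}$ for all $\mu\preceq\nu$ in $\cS$;
(iii) $\ov(\mu,\nu)\ge1-n^{-1/10}$ whenever $\nu$ covers $\mu$.
\end{lemma}

\begin{proof}
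With probability at least $1-2/n$, all costs are at least $n^{-3}$.
We count only outcomes in this event, on which all totals lie in $[n^{-2},n]$.

Fix matchings $\mu$ and $\nu$ that differ for exactly $k$ men, allowing $k=0$.
Write $u,v,s,t$ for the costs and totals under $\mu$, and $u',v',s',t'$ for those under $\nu$.
If both are stable and $\mu\preceq\nu$, then $u'-u$ and $v-v'$ are nonnegative, and each is supported on a fixed set of $k$ agents.
Put
\[
A\equiv st',\qquad B\equiv s(t-t'),\qquad C\equiv(s'-s)t',\qquad H\equiv A+B+C.
\]

Condition on the costs of the $n+k$ pairs that are couples in $\mu$ or $\nu$.
Every other pair independently blocks at least one of the two matchings with probability $u_iv_j+u'_iv'_j-u_iv'_j$.
The sum of this expression over all $n^2$ pairs is $H$.
Over the couples of any matching, the sum of $u_iv_j$ is at most $\min(s,t)\le\sqrt{st}\le\sqrt H$, and the same bound holds for $u'_iv'_j$.
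The $n+k$ excluded pairs therefore contribute at most $4\sqrt H$.
Hence both matchings are stable with conditional probability at most $\exp(-H+4\sqrt H)$.

Next, we integrate over $u$, $v'$, $u'-u$ and $v-v'$, dropping the upper bounds on their coordinates.
The sum $y$ of $k$ nonnegative coordinates has volume element $y^{k-1}dy/(k-1)!$.
For fixed $s$, the map $(t',t-t',s'-s)\mapsto(A,B,C)$ has Jacobian $sA$, and $(s'-s)(t-t')=BC/A$.
The resulting volume element is
\[
\frac{A^{n-k-1}}{((n-1)!)^2}\,dA\;\frac{B^{k-1}dB}{(k-1)!}\;\frac{C^{k-1}dC}{(k-1)!}\;\frac{ds}s.
\]
For $k=0$, the same formula holds with $B=C=0$ and their two factors omitted.
We have $A^{-1}\le n^4$ and $\int ds/s\le3\ln n$, and there are at most $(n!)^2/(n-k)!$ choices of $(\mu,\nu)$.
Thus, the expected number of stable pairs $\mu\preceq\nu$ with this $k$ and with $(A,B,C)$ in a set $\cA$ is at most
\begin{equation}\label{eq:count}
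3n^6\ln n\cdot\E_\Gamma\big[\mathbf 1_{\cA}\,e^{4\sqrt H}\big]\le e^{c\sqrt n}\,\Pr{}_\Gamma(\cA)^{1/2}.
\end{equation}
Here the subscript $\Gamma$ means that $A,B,C$ are independent gamma variables with shapes $n-k+1,k,k$.
The inequality follows from Cauchy--Schwarz and
\[
\E_\Gamma e^{8\sqrt H}\le\E_\Gamma e^{4\sqrt n+4H/\sqrt n}\le e^{4\sqrt n}(1-4/\sqrt n)^{-2n-1}\le e^{c\sqrt n}.
\]

By the Chernoff bound, the inequalities
\begin{equation}\label{eq:typical}
|A-(n-k)|\le n^{4/5},\qquad|B-k|\le n^{4/5},\qquad|C-k|\le n^{4/5}
\end{equation}
fail with $\Gamma$-probability at most $\exp(-n^{3/5}/c)$.
Summing \eqref{eq:count} over $k$ shows that, w.p.a.1, they hold for all stable pairs $\mu\preceq\nu$.
The case $k=0$ gives (i), and the identity $s/s'=A/(A+C)$ gives (ii).

If $\nu$ covers $\mu$, then (F1) and the stability of $\mu$ imply that no pair has both $U_{i,j}<u'_i$ and $V_{i,j}<v_j$.
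As above, this has conditional probability at most $\exp(-s't+2\sqrt{s't})$.
Now $s't=H+J$ with $J\equiv BC/A$, so this bound is at most $\exp(-H+2\sqrt H+2-J/2)$.
If $k\ge n^{9/10}$ and \eqref{eq:typical} holds, then $J\ge n^{4/5}/8$.
The expected number of such covering pairs is therefore at most $\exp(c\sqrt n-n^{4/5}/16)\to0$, which proves (iii).
\end{proof}

\begin{lemma}\label{lem:null}
Under $P_0$, w.p.a.1, the conclusions of Theorem \ref{th:overlap} hold, and $s(\mu),t(\mu)\le2n/\ln n$ for all $\mu\in\cS$.
\end{lemma}

\begin{proof}
Take $\mu,\nu\in\cS$.
Let $p_1$ be the fraction of men who strictly prefer $\nu$, and let $p_2$ be the fraction who strictly prefer $\mu$.
We may assume $p_1\le p_2$.
By Lemma \ref{lem:pairs}(ii), up to errors $O(n^{-1/5})$,
\[
\frac{s(\mu\wedge\nu)}{s(\mu)}=1-p_1,\qquad
\frac{s(\mu)}{s(\mu\vee\nu)}=1-p_2,\qquad
\frac{s(\mu\wedge\nu)}{s(\mu\vee\nu)}=1-p_1-p_2.
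\]
The third ratio is the product of the first two, so $p_1p_2=O(n^{-1/5})$.
Hence $p_1=O(n^{-1/10})$, which is part (ii) of the theorem.
We also have $s(\mu\wedge\nu)/s(\nu)=1-p_2+O(n^{-1/5})$, and therefore
\[
\frac{s(\mu)}{s(\nu)}=1-p_2+O(n^{-1/10})=\ov(\mu,\nu)+O(n^{-1/10}).
\]
This ratio is at most $1+O(n^{-1/10})$, so it differs from $e^{-|\tau(\mu)-\tau(\nu)|}$ by $O(n^{-1/10})$.
Part (i) follows.

By the Dvoretzky--Kiefer--Wolfowitz inequality, w.p.a.1 every cost is within $\sqrt{\ln n/n}$ of its rank divided by $n$.
Then (F2) and symmetry show that both $s(\mu^W)$ and $t(\mu^M)$ equal $(1+o_P(1))n/\ln n$.
This bounds all totals, by (F1), and Lemma \ref{lem:pairs}(i) gives $s(\mu^M)=(1+o_P(1))\ln n$.
Finally, by Lemma \ref{lem:pairs}(ii)--(iii), the position moves in steps of $O(n^{-1/10})$ along a maximal chain from $\mu^M$ to $\mu^W$.
This proves part (iii).
\end{proof}

To pass from $P_0$ to $P$, we show that $\cS$ is determined by a small part of the preferences.
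Call a pair \textit{revealed} if $U_{i,j}V_{i,j}\le M/n$.
Let $\cC$ record the set of revealed pairs and their costs.
Let $\cE_j$ be the set of men in a revealed pair with woman $j$, and let $\cC_j$ be her part of $\cC$.
Under $P_0$, each pair is revealed with probability
\[
p=\frac Mn\Big(1+\ln\frac nM\Big)\le\frac{50(\ln n)^3}{n}.
\]
Let $\cS^\circ$ be the set of stable $\mu$ with $\max_iu_i(\mu)\cdot\max_jv_j(\mu)\le M/n$.
For a matching that satisfies this inequality, all couples and all potential blocking pairs are revealed.
Hence $\cS^\circ$ is a function of $\cC$.
Call a stable matching \textit{tight} if
\[
st\ge n/2,\qquad\max_i\widehat u_i\le m/t,\qquad\max_j\widehat v_j\le m/s.
\]
Every tight matching belongs to $\cS^\circ$.

\begin{lemma}\label{lem:good}
There is an event $\Omega$, determined by $\cC$ and invariant under relabeling the agents, such that $P_0(\Omega)\to1$ and the following hold on $\Omega$:
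\begin{enumerate}
\item[(i)] $\cS=\cS^\circ$, and every stable matching is tight;
\item[(ii)] $|\cS|\le n^2$, and the conclusions of Theorem \ref{th:overlap} hold;
\item[(iii)] every agent is in at most $L$ revealed pairs, and $\xi_{i,j},\zeta_{i,j}\le3\ln n$ on these pairs;
\item[(iv)] $\sum_i(\xi_{i,\mu(i)}+\zeta_{i,\mu(i)})\le cn\ln\ln n/\ln n$ for all $\mu\in\cS$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that (i) is determined by $\cC$.
For $\mu\in\cS^\circ$, the conditions $st\ge n/2$, $\max u_i\le m/t$ and $\max v_j\le m/s$ are necessary for tightness and can be read from $\cC$.
When they hold, tightness depends only on the pairs with $U_{i,j}\le m/t$ and $V_{i,j}\le m/s$, and these are all revealed.
So $\cC$ determines whether $\cS^\circ$ is nonempty and consists of tight matchings.

Suppose that it is.
If $\nu$ covers a tight matching $\mu$, then (F1) gives $u_i(\nu)\le\widehat u_i(\mu)$ and $v_j(\nu)\le v_j(\mu)$, so $\nu\in\cS^\circ$.
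The same holds, by symmetry, if $\mu$ covers $\nu$.
The covering graph of a finite lattice is connected, so (i) follows.
The converse is immediate.
Given (i), properties (ii)--(iv) involve only $\cC$, and we let $\Omega$ be the event that all four hold.

It remains to bound the probabilities.
Fix $\mu$ and $i$, and condition on the costs of the couples of $\mu$.
The event $\widehat u_i>m/t$ is empty unless $m/t<1$, in which case its probability is at most
\[
\prod_{j\ne\mu(i)}(1-mv_j/t)\le e^{1-m}.
\]
If $\mu$ is stable, it remains stable after $i$ and $\mu(i)$ are deleted.
The latter event is conditionally independent of the former, and by (F2) its unconditional probability is $O(n\ln n)/(n-1)!$.
Summing over $\mu$ and $i$ gives $O(n^3\ln n)e^{-m}\to0$.
The same argument applies to $\widehat v_j$.
With Lemma \ref{lem:pairs}(i), this proves that (i) holds w.p.a.1.

Property (ii) follows from (F2), Markov's inequality and Lemma \ref{lem:null}.
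Property (iii) follows from the Chernoff and union bounds.
For (iv), let $q\equiv4\ln\ln n$.
If $\xi_{i,j}\le q$, then $\xi_{i,j}\le(1+q)U_{i,j}$.
By Lemma \ref{lem:null}, such couples contribute at most $2(1+q)n/\ln n$ to $\sum_i\xi_{i,\mu(i)}$.
If $\xi_{i,j}>q$ and the pair is revealed, then $V_{i,j}\le2M/n$.
The sum of $\xi_{i,j}$ over all such pairs has expectation at most $2nM(1+q)e^{-q}=o(n/\ln n)$.
Markov's inequality, and the same bounds for $\zeta$, complete the proof.
\end{proof}

We now introduce an auxiliary law $\tP$ for $\cC$ and the characteristics.
Call $\cC_j$ \textit{regular} if $|\cE_j|\le L$ and $\xi_{i,j},\zeta_{i,j}\le3\ln n$ for all $i\in\cE_j$.
Put
\[
\lambda_{i,j}\equiv\alpha(1-\xi_{i,j})+\beta(1-\zeta_{i,j}),\qquad
\ell_j(z)\equiv\sum_{i\in\cE_j}\lambda_{i,j}^\top w(x_i,z)
\]
if $\cC_j$ is regular, and put $\ell_j\equiv0$ otherwise.
Then $\sup_z|\ell_j(z)|=\tO(n^{-1/2})$ and $\int\ell_j\,dG=0$.
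Under $\tP$, the variables $\cC$ and $\mathbf x$ are independent and have their $P_0$-laws.
Given them, the $z_j$ are independent, with densities $1+\ell_j$ with respect to $G$.
When we work under $\tP$ on $\Omega$, the symbol $\cS$ stands for $\cS^\circ$.

\begin{lemma}\label{lem:tv}
As laws of $\cC$ and the characteristics, $d_{\mathrm{TV}}(P,\tP)=\tO(n^{-1/2})$.
\end{lemma}

\begin{proof}
Given $\mathbf x$, the pairs $(\cC_j,z_j)$ are independent across $j$ under both laws.
Squared Hellinger distance is subadditive over products.
It therefore suffices to show that the squared Hellinger distance for one woman, averaged over $\mathbf x$, is $\tO(n^{-2})$.

Given $x_i$ and $z_j=z$, write $w_i\equiv w(x_i,z)$.
Under $P$, the variables $\xi_{i,j}$ and $\zeta_{i,j}$ are independent exponentials with rates $a=e^{w_i^\top\alpha}$ and $b=e^{w_i^\top\beta}$.
On the event that both are at most $3\ln n$, their likelihood ratio with respect to $P_0$ is
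\[
ab\,e^{-(a-1)\xi_{i,j}-(b-1)\zeta_{i,j}}=1+\lambda_{i,j}^\top w_i+\tO(n^{-1}).
\]
The complementary event has probability $O(n^{-3})$ under $P$ and under $P_0$.
Integrating over the revealed region, we find that the pair is revealed with probability
\[
p_i=p+\psi^\top w_i+\tO(n^{-2}),
\]
where $\psi$ is a nonrandom vector with $\|\psi\|=\tO(n^{-3/2})$.
In particular, $p_i\le2p$, so $\cC_j$ is irregular with probability $O(n^{-2})$ under either law.
Irregular outcomes thus contribute $O(n^{-2})$ to the squared Hellinger distance.

On regular outcomes, the density $f$ of $(\cC_j,z_j)$ under $P$, relative to $P_0$, is the product of the above likelihood ratios over $i\in\cE_j$ and of $(1-p_i)/(1-p)$ over $i\notin\cE_j$.
Hence
\[
\ln f=\ell_j(z)-R(z)+\tO(n^{-1}),\qquad R(z)\equiv\frac{\psi^\top\sum_{i=1}^nw(x_i,z)}{1-p}.
\]
Both $\ell_j$ and $R$ are uniformly $\tO(n^{-1/2})$, so $f=1+\ell_j-R+\tO(n^{-1})$.
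It follows that $(\sqrt f-\sqrt{1+\ell_j})^2\le cR^2+\tO(n^{-2})$.
For each $z$, the vectors $w(x_i,z)$ are independent and centered, so $\E R^2=\tO(n^{-2})$.
\end{proof}

\medskip\noindent\textbf{Proof of Theorem \ref{th:overlap}}

Since $\tP(\Omega)=P_0(\Omega)\to1$, Lemma \ref{lem:tv} gives $P(\Omega)\to1$.
Now apply Lemma \ref{lem:good}(ii).\qed

\bigskip\noindent\textbf{Proof of Theorem \ref{th:ou}}

By Lemma \ref{lem:tv} and a maximal coupling, it suffices to construct $Y$ under $\tP$.
Fix a value of $\cC$ for which $\Omega$ holds.
Given $(\cC,\mathbf x)$, the statistic $Z_n(\mu)=n^{-1/2}\sum_jw(x_{\mu^{-1}(j)},z_j)$ is a sum of independent terms.

\textit{Step 1: conditional moments.}
The conditional mean of $Z_n(\mu)$ is
\[
\bar Z(\mu)=\frac1{\sqrt n}\sum_j\sum_{i\in\cE_j}\Phi(x_{\mu^{-1}(j)},x_i)\lambda_{i,j}.
\]
By \eqref{eq:Phi} and Lemma \ref{lem:good}(iv), its expectation over $\mathbf x$ is
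\[
h-\frac1{\sqrt n}\sum_i\big(\alpha\xi_{i,\mu(i)}+\beta\zeta_{i,\mu(i)}\big)=h+O\Big(\frac{\ln\ln n}{\sqrt{\ln n}}\Big).
\]
Changing one $x_i$ affects at most $2L$ terms, and hence changes $\bar Z(\mu)$ by $\tO(n^{-1})$.
Similarly, the conditional covariance of $Z_n(\mu)$ and $Z_n(\nu)$ is
\[
\frac1n\sum_j\Phi(x_{\mu^{-1}(j)},x_{\nu^{-1}(j)})+\tO(n^{-1/2}).
\]
The leading term has expectation $\ov(\mu,\nu)I_d$, and it changes by $O(n^{-1})$ when one $x_i$ changes.
Apply (F3) to each coordinate, and take a union bound over the at most $n^4$ pairs in $\cS$.
With Theorem \ref{th:overlap}(i), we obtain, w.p.a.1 and for all $\mu,\nu\in\cS$,
\begin{align}
\|\bar Z(\mu)-h\|&\le c\ln\ln n/\sqrt{\ln n},\label{eq:mean}\\
\mathrm{Cov}\big(Z_n(\mu),Z_n(\nu)\mid\cC,\mathbf x\big)&=e^{-|\tau(\mu)-\tau(\nu)|}I_d+O(n^{-1/10}).\label{eq:cov}
\end{align}
From now on, we also fix such an $\mathbf x$, and we write $Z^\circ\equiv Z_n-\bar Z$.

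\textit{Step 2: reduction to a grid.}
Let $\mathcal T$ be the set of multiples of $(\ln n)^{-3}$ in $[\tau(\mu^M),\tau(\mu^W)]$, so that $|\mathcal T|\le(\ln n)^4$.
For $\sigma\in\mathcal T$, choose $\nu_\sigma\in\cS$ with $|\tau(\nu_\sigma)-\sigma|\le cn^{-1/10}$.
For $\mu\in\cS$, let $\sigma(\mu)$ be a grid point nearest to $\tau(\mu)$.
By Theorem \ref{th:overlap}(i), the matchings $\mu$ and $\nu_{\sigma(\mu)}$ differ in at most $2n(\ln n)^{-3}$ couples.
So $Z^\circ(\mu)-Z^\circ(\nu_{\sigma(\mu)})$ is a sum of at most this many independent centered terms, each bounded by $c/\sqrt n$.
Hoeffding's inequality and $|\cS|\le n^2$ give
\begin{equation}\label{eq:grid}
\max_{\mu\in\cS}\|Z^\circ(\mu)-Z^\circ(\nu_{\sigma(\mu)})\|=O_P(1/\ln n).
\end{equation}

\textit{Step 3: Gaussian coupling.}
The vector $(Z^\circ(\nu_\sigma))_{\sigma\in\mathcal T}$ has dimension $\tO(1)$, and it is a sum of $n$ independent centered vectors of norm $\tO(n^{-1/2})$.
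Apply (F4) with $\delta=1/\ln n$, so that $B=\tO(n^{-1/2})$.
The vector is then within $O_P(1/\ln n)$ of $\widehat\Sigma^{1/2}N$, where $\widehat\Sigma$ is its covariance matrix and $N$ is standard normal.

Let $\Sigma$ be the covariance matrix of $(Y(\sigma))_{\sigma\in\mathcal T}$.
By \eqref{eq:cov} and the square-root inequality for positive semidefinite matrices (Bhatia, 1997, Chapter X),
\[
\|\widehat\Sigma^{1/2}-\Sigma^{1/2}\|\le\|\widehat\Sigma-\Sigma\|^{1/2}=\tO(n^{-1/20}).
\]
Set $(Y(\sigma))_{\sigma\in\mathcal T}\equiv\Sigma^{1/2}N$, and draw the rest of the path from its conditional law.
For the excluded values of $(\cC,\mathbf x)$, draw $Y$ independently.
The conditional law of $Y$ is then the same for all $(\cC,\mathbf x)$, so $Y$ is independent of $(\cC,\mathbf x)$ under $\tP$.

Finally, the representation $dY=-Y\,d\sigma+\sqrt2\,d\mathbb W$, with $\mathbb W$ a Brownian motion, and the Brownian modulus of continuity give
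\begin{equation}\label{eq:modulus}
\sup\big\{\|Y(\sigma)-Y(\sigma')\|:\sigma,\sigma'\in[0,\ln n],\ |\sigma-\sigma'|\le(\ln n)^{-3}\big\}=O_P(1/\ln n).
\end{equation}
Combining \eqref{eq:mean}, \eqref{eq:grid}, the coupling and \eqref{eq:modulus} bounds the total error by $O_P(\ln\ln n/\sqrt{\ln n})$.\qed

\bigskip\noindent\textbf{Proof of Theorem \ref{th:lil}}

(ii) By Theorem \ref{th:ou}, Theorem \ref{th:overlap}(iii) and \eqref{eq:modulus}, the quantity $\max_{\cS}\|Z_n(\mu)-h\|$ is within $o_P(1/r_n)$ of the supremum of $\|Y\|$ over $[\tau(\mu^M),\tau(\mu^W)]$.
W.p.a.1, this interval contains $[2\ln\ln n,\ln n-2\ln\ln n]$ and is contained in $[0,\ln n]$.
Both deterministic intervals have length $(1+o(1))\ln n$, so (F5) gives the stated limit for each of them.

(i) Part (ii) implies that $\max_{\cS}\|Z_n(\mu)-h\|/r_n\to1$ in probability.
For the other inclusion, consider the points $\sigma_l$ in \eqref{eq:bulk}.
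By the Markov property,
\[
Y(\sigma_l)=(\ln n)^{-1}Y(\sigma_{l-1})+\sqrt{1-(\ln n)^{-2}}\,N_l,
\]
where $N_1,\dots,N_K$ are independent standard normal vectors.
Together with Theorem \ref{th:ou} and \eqref{eq:modulus}, this gives
\begin{equation}\label{eq:iid}
\max_{1\le l\le K}\|Z_n(\mu_l)-h-N_l\|=o_P\big((\ln n)^{-1/3}\big).
\end{equation}
For a fixed $y$ with $\|y\|<1$, we have $\Pr(\|N_l-r_ny\|\le1)\ge(\ln n)^{-\|y\|^2-o(1)}$.
Since $K=(\ln n)^{1-o(1)}$, w.p.a.1 some $N_l$ is within one of $r_ny$.
Applying this to a finite net of the open unit ball proves (i).

(iii) On $\Omega$, the position of the selected matching is a function of $\cC$ and of an independent randomization.
Under $\tP$, it is therefore independent of the stationary process $Y$.
The claim follows from Theorem \ref{th:ou} and Lemma \ref{lem:tv}.\qed

\begin{lemma}\label{lem:law}
Under $\tP(\,\cdot\mid\Omega)$, the law of $D_n(\mu_l)$ is within $\tO(n^{-1/4})$ of $Q_h$ in total variation, uniformly in $1\le l\le K$.
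\end{lemma}

\begin{proof}
We use the chi-square method for mixtures (Ingster and Suslina, 2003).
Write $\mu=\mu_l$.
Given $(\cC,\mathbf x)$, the variables $z_{\mu(i)}$ are independent with densities $1+a_i+e_i$, where
\[
a_i(z)\equiv\theta^\top w(x_i,z),\qquad e_i(z)\equiv\sum_{k}\rho_{i,k}^\top w(x_k,z).
\]
The coefficients are $\rho_{i,i}\equiv-\alpha\xi_{i,\mu(i)}-\beta\zeta_{i,\mu(i)}$ and, for $k\ne i$, $\rho_{i,k}\equiv\lambda_{k,\mu(i)}\mathbf 1\{k\in\cE_{\mu(i)}\}$.
Under $Q_h$, the corresponding densities are $1+a_i$.

By \eqref{eq:bulk} and Lemma \ref{lem:good}(i)--(ii), both $s(\mu)$ and $t(\mu)$ are at least $n^{1/3}/c$.
Tightness then shows that all costs in $\mu$ are $\tO(n^{-1/3})$, so $\|\rho_{i,i}\|=\tO(n^{-5/6})$.
The off-diagonal coefficients are $\tO(n^{-1/2})$.
They are supported on the directed graph $\cH\equiv\{(i,k):k\ne i,\ k\in\cE_{\mu(i)}\}$, whose in-degrees and out-degrees are at most $L$.
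The pair $(\rho,\cH)$ is independent of $\mathbf x$, and its law is invariant under relabeling the men.

Let $(\rho',\cH')$ be an independent copy, and define $e'_i$ from $\rho'$ and the same $\mathbf x$.
The functions $a_i,e_i,e'_i$ integrate to zero and are uniformly $\tO(n^{-1/2})$.
Hence the chi-square divergence from $Q_h$ satisfies
\[
1+\chi^2=\E\prod_i\Big(1+\int\frac{e_ie'_i}{1+a_i}\,dG\Big)\le e^{\tO(n^{-1/2})}\,\E e^{S},\qquad S\equiv\sum_i\int e_ie'_i\,dG.
\]
Given the two copies, changing one $x_k$ changes $S$ by $\tO(n^{-1})$.
By \eqref{eq:Phi}, the conditional mean of $S$ is
\[
\sum_{i,k}\rho_{i,k}^\top\rho'_{i,k}\le\tO(n^{-2/3})+\vartheta\,|\cH\cap\cH'|
\]
for a nonrandom $\vartheta=\tO(n^{-1})$.
So (F3) yields $\E e^S\le e^{\tO(n^{-2/3})}\E e^{\vartheta|\cH\cap\cH'|}$.

Relabel $\cH'$ by an independent uniform permutation, which does not change the joint law.
Given the two graphs before relabeling, the size of the intersection has mean at most $(nL)^2/(n(n-1))$.
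A transposition changes it by at most $4L$.
The permutation case of (F3) gives $\E e^{\vartheta|\cH\cap\cH'|}\le e^{\tO(n^{-1})}$.
Therefore $\chi^2=\tO(n^{-1/2})$, and the lemma follows from $d_{\mathrm{TV}}\le\sqrt{\chi^2}$.
\end{proof}

\medskip\noindent\textbf{Proof of Theorem \ref{th:mimic}}

Use the rule \eqref{eq:weights}.
Put $\Delta\equiv g-h$ and $\bar R\equiv(\ln n)^{1-\eta}$.
By Lemmas \ref{lem:tv} and \ref{lem:law}, every measurable $f$ with values in $[0,1]$ satisfies
\begin{equation}\label{eq:onesided}
\E\big[\mathbf 1_\Omega f(D_n(\mu_l))\big]\le\int f\,dQ_h+\tO(n^{-1/4}).
\end{equation}

We first show that $K^{-1}\sum_l\pi_l\to1$ in probability.
Under $Q_h$, Hoeffding's inequality shows that the sample average of $ww^\top$ is within $\tO(n^{-1/2})$ of $I_d$ with probability $1-O(n^{-1})$.
By \eqref{eq:onesided}, w.p.a.1 this holds in all $K$ samples $D_n(\mu_l)$.
Since $\|g\|$ and $\|h\|$ are $\tO(1)$, a Taylor expansion and \eqref{eq:iid} give, uniformly in $l$,
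\[
\ln\frac{dQ_g}{dQ_h}\big(D_n(\mu_l)\big)=\Delta^\top Z_n(\mu_l)-\frac{\|g\|^2-\|h\|^2}2+o_P(1)=\Delta^\top N_l-\frac{\|\Delta\|^2}2+o_P(1).
\]
Thus $\pi_l=(1+o_P(1))\pi_l^\circ$ uniformly in $l$, where the variables
\[
\pi_l^\circ\equiv\min\big\{\exp(\Delta^\top N_l-\|\Delta\|^2/2),\ \bar R\big\}
\]
are independent.
A Gaussian change of measure gives
\[
1\ge\E\pi_l^\circ\ge\Pr\big(\Delta^\top N_l+\|\Delta\|^2/2\le\ln\bar R\big)\to1,
\]
because $\ln\bar R-\|\Delta\|^2/2\ge\eta(1-\eta)\ln\ln n$ and $\|\Delta\|\le r_n$.
Also, $\mathrm{Var}\,\pi_l^\circ\le\bar R=o(K)$.
Chebyshev's inequality proves the claim.

Now fix $\delta\in(0,1)$, and let $\mu$ be the selected matching.
For every measurable set $\cA$,
\[
\Pr(D_n(\mu)\in\cA)\le P(\Omega^c)+\Pr\Big(\sum_l\pi_l<(1-\delta)K\Big)+\frac{\sum_l\E[\mathbf 1_\Omega\mathbf 1_{\cA}(D_n(\mu_l))\pi_l]}{(1-\delta)K}.
\]
By \eqref{eq:onesided} and \eqref{eq:weights}, each expectation on the right is at most $Q_g(\cA)+\bar R\cdot\tO(n^{-1/4})$.
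Hence
\[
\sup_{\cA}\{\Pr(D_n(\mu)\in\cA)-Q_g(\cA)\}\le\frac{\delta}{1-\delta}+o(1).
\]
The left side is the total variation distance, and $\delta$ is arbitrary.\qed

\bigskip\noindent\textbf{Proof of Theorem \ref{th:minimax}}

The guarantees for the estimator in (i) and the test in (ii) follow from Theorem \ref{th:lil}(i).
For the coverage in (iii), the worst rule maximizes $\|Z_n(\mu)-h\|$ over $\cS$, so Theorem \ref{th:lil}(ii) applies.
For the lower bounds, we take $\beta=0$ and fix a unit vector $e$.
All parameters used below belong to $\Theta_n$ for large $n$.

(i) By Theorem \ref{th:mimic}, both markets with $h=\pm(1-\eta/2)r_ne$ can imitate $Q_0$.
The balls of radius $(1-\eta)r_n$ around these two points are disjoint.
Under $Q_0$, the vector $\sqrt n\,\widetilde\theta_n$ therefore misses one of them with probability at least $1/2$.

(ii) If $\kappa<2$, the markets with $h=0$ and $h=\kappa r_ne$ can both imitate $Q_g$ with $g=\kappa r_ne/2$.
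The two laws of the data are then within $o(1)$ in total variation.

(iii) If $\alpha=\beta=0$ and $\mu^M$ is selected, the matching is independent of the characteristics, so the data have law $Q_0$.
For any fixed $\eta\in(0,1)$, every market with $\sqrt n\|\theta\|\le(1-\eta)r_n$ can imitate $Q_0$.
Hence the confidence set contains each such $\theta$ with $Q_0$-probability at least $1-\gamma-o(1)$, uniformly in $\theta$.
Integrate over $\theta$, and then let $\eta\to0$.\qed

\end{document}
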